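\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbf R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Gt}{G^{\rm tan}}
\newcommand{\pf}{\noindent\textsl{Proof: }}
\newcommand{\eop}{\hfill$\Box$\medskip}
\newtheorem{theo}{\textsc{Theorem}}[section]
\newtheorem{pro}[theo]{\textsc{Proposition}}
\newtheorem{lem}[theo]{\textsc{Lemma}}
\newtheorem{cor}[theo]{\textsc{Corollary}}
\newtheorem{defi}[theo]{\textsc{Definition}}

\begin{document}
\title{\bf\Large Conical and Cylindrical Singularities in an Unstable\\ Free Boundary Problem:\\ Classification and Uniqueness in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\small\bf Abstract}
We study $\Delta u=-\chi_{\{u>0\}}$ and the combustion model
$$\partial_tu-\Delta u=\chi_{\{u>0\}}$$
in arbitrary dimension. At every singular point where the quadratic bound on $u$ fails, the blow-up limit is {\em unique} and belongs to an explicit {\em finite list} of stationary cones and shrinking cylinders. Every member of the list occurs. We confine the nearby singular set to a $C^1$-manifold of optimal dimension and find the rate of convergence to the cones.\\
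For advancing combustion fronts the classification is complete: every singularity is a shrinking round sphere or cylinder, the ignition time is $C^{1,1}$ and twice differentiable everywhere, and in three dimensions the front is smooth at almost every time.

\medskip
\noindent{\small{\bf AMS Classification:} 35R35, 35J61, 35K58, 35B65.}\\
{\small{\bf Keywords:} free boundary, unstable obstacle problem, solid combustion, unique blow-up, singular set, unimodality}

\section{Introduction}
The subject of this paper is the singular set $\Sigma=\{u=0\}\cap\{\nabla u=0\}$ in the unstable free boundary problem
\begin{equation}\label{ell}
\Delta u=-\chi_{\{u>0\}}\quad\hbox{in }\Omega\subset\R^n
\end{equation}
and in its parabolic counterpart
\begin{equation}\label{par}
\partial_tu-\Delta u=\chi_{\{u>0\}}\quad\hbox{in }\Omega\times I ,
\end{equation}
which models solid combustion with ignition temperature (see \cite{MW}). Most of our results hold for
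\begin{equation}\label{gen}
\partial_tu-\Delta u=f\chi_{\{u>0\}}+h,\qquad f>0,\quad f,h\hbox{ H\"older continuous}.
\end{equation}
Stationary solutions of (\ref{gen}) describe composite membranes \cite{CGIKO} and rotating fluid stars \cite{CF}.

J. Andersson and G.S. Weiss \cite{AW} constructed a solution of (\ref{ell}) with a cross-shaped singular point at which $u$ is not bounded by a multiple of $|x|^2$. Such points are called {\em supercharacteristic}. By a result of R. Monneau and G.S. Weiss \cite[Proposition 5.1]{MW}, their normalized blow-up limits are harmonic quadratic polynomials. Which polynomials appear, whether the limit depends on the subsequence, and how regular the singular set is, are questions (i)--(iii) of \cite{ASW2}. J. Andersson, H. Shahgholian and G.S. Weiss answered them in $\R^2$ \cite{ASW1} and in $\R^3$ \cite{ASW2}, where only three polynomials survive. A. Minne \cite{Mi} extended this to variable coefficients. For $n\ge4$, the paper \cite{ASW3} treats points at which some blow-up limit is the planar cross $x_1^2-x_2^2$. To our knowledge the remaining points have not been classified for any $n\ge4$.

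For (\ref{par}), M. Allen and G. Bokolo-Tamba \cite{AB} considered advancing fronts, $\partial_tu\ge c>0$, and proved that the free boundary is a $C^{1,\alpha/2}$-hypersurface of space-time. We know of no classification of the singularities of these fronts.

Here we answer the three questions in every dimension. For $k,l\ge1$ let
\begin{align*}
p_{k,l}&=c_{k,l}\Big(\frac{x_1^2+\dots+x_k^2}{k}-\frac{x_{k+1}^2+\dots+x_{k+l}^2}{l}\Big)&&(k+l\le n),\\
p_k&=c_k\Big(\frac{x_1^2+\dots+x_k^2}{k}+2t\Big)&&(k\le n),
\end{align*}
where
$$c_{k,l}=\frac{k^{k/2}\,l^{l/2}}{(k+l)^{(k+l)/2}}\,\frac{\Gamma(\frac{k+l}2)}{\Gamma(\frac k2)\Gamma(\frac l2)},\qquad c_k=\frac{(k/2e)^{k/2}}{\Gamma(\frac k2)} .$$
We call $p_{k,l}$ a {\em cone} and $\pm p_k$ a {\em cylinder}. We prove that at every supercharacteristic point $z^0=(x^0,t^0)$ of a solution of (\ref{gen})
$$\frac{u(x^0+rx,t^0+r^2t)}{r^2|\log r|}\longrightarrow f(z^0)\,p(x,t)\quad\hbox{as }r\to0,$$
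where $p$ is, in suitable orthonormal coordinates, a cone or a cylinder (Theorem \ref{main}). No minimality or stability is assumed. For (\ref{ell}) exactly the $n(n-1)/2$ cones occur (Proposition \ref{examples}), so the axial symmetry found in \cite{ASW2} does not persist for $n\ge4$. Near $x^0$ the singular set at time $t^0$ lies in a $C^1$-manifold tangent to $\ker D^2p$ (Theorem \ref{manifold}). The rate of convergence to a cone is $|\log r|^{-2/(m+2)}$ with $m=\max(k,l)$ (Theorem \ref{rate}), and this is optimal when $m\ge2$.

For advancing fronts we show that {\em every} singular point is supercharacteristic and has some $p_k$ as its blow-up limit (Theorem \ref{adv}). Thus unburnt regions vanish or pinch off as round spheres and cylinders. The consequences in Corollary \ref{time} parallel the theory of mean convex mean curvature flow due to B. White \cite{Wh} and T.H. Colding and W.P. Minicozzi \cite{CM1,CM2}. For solutions that are not advancing, singular points of at most quadratic growth are not treated here.

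From \cite{ASW1,ASW2} we take the idea of following the quadratic part $A$ of $u$ through the scales as a perturbed finite-dimensional dynamical system. In those papers the system is analyzed by explicit estimates of Fourier coefficients. We use instead that it is the gradient flow of the expected positive part of a Gaussian quadratic form. The gradient commutes with $A$, so the eigenspaces are moved only by an integrable error, and this gives uniqueness. The critical directions are found from Yamazato's unimodality theorem \cite{Ya}. The device of combining unimodality with the addition of an exponential variable is known from extremal problems for Gaussian quadratic forms, see \cite{SB}.

\section{Notation}
Points are written $z=(x,t)$, $I$ is an open interval, and $\nabla$, $D^2$ act on $x$ only. We set
$$Q_r(z^0)=B_r(x^0)\times(t^0-r^2,t^0+r^2),\qquad u_{z^0,r}(x,t)=\frac{u(x^0+rx,t^0+r^2t)}{r^2},$$
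and omit the center if it is $0$. Solutions belong to $W^{2,1}_{q,\rm loc}$ for all $q<\infty$ and satisfy the equation a.e., so $u$ and $\nabla u$ are continuous. Solutions of (\ref{ell}) are regarded as stationary solutions of (\ref{par}).

The letter $A$ denotes a symmetric $n\times n$ matrix with eigenvalues $a_1\ge\dots\ge a_n$. We write $A:B=\tr(AB)$, $|A|^2=A:A$, $\theta=A/|A|$, and
$$p_A(x,t)=\tfrac12\,x\cdot Ax+t\tr A,\qquad q_A(x)=2p_A(x,-\tfrac12)=x\cdot Ax-\tr A .$$
We call $\bar A$ a {\em profile} if $p_{\bar A}$ is a cone or a cylinder in some orthonormal coordinates. Finally $\gamma$ denotes both the standard Gaussian measure on $\R^n$ and its density, and $y^\pm=\max(\pm y,0)$.

\section{Preliminaries}
\begin{defi}[Supercharacteristic points, advancing solutions]
A point $z^0\in\Sigma$ is supercharacteristic if $\limsup_{r\to0}r^{-2}\sup_{Q_r(z^0)}|u|=\infty$. A solution of (\ref{par}) is advancing if $\partial_tu$ is locally bounded from below by positive constants.
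\end{defi}
For (\ref{ell}), the supercharacteristic points are those of case 1) in \cite[Proposition 5.1]{MW}. We quote two classical results.

\begin{theo}[Yamazato \cite{Ya}]\label{yam}
Suppose that an infinitely divisible law on $\R$ has L\'evy measure $\kappa(y)|y|^{-1}dy$, with $\kappa$ non-decreasing on $(-\infty,0)$ and non-increasing on $(0,\infty)$. Then it is unimodal: for some $y_0$, called a mode, its distribution function is convex on $(-\infty,y_0)$ and concave on $(y_0,\infty)$.
\end{theo}

\begin{theo}[Whitney \cite{Wy}]\label{whitney}
Let $K\subset\R^n$ be compact and let $\xi:K\to\R^n$ be continuous, with $\xi(x)\cdot(x'-x)=o(|x'-x|)$ uniformly for $x,x'\in K$. Then some function in $C^1(\R^n)$ vanishes on $K$ and has gradient $\xi$ there.
\end{theo}

The next lemma is a standard application of the hodograph transform \cite{KN}.
\begin{lem}[Regular points]\label{reg}
Let $\partial_tv-\Delta v=b\chi_{\{v>0\}}$ in $Q_1$ with a constant $b\in[0,L]$. Suppose that $|v|\le L$, $v(0)=0$ and $\partial_nv(0)\ge1/L$. Then, in a neighborhood of $0$ depending only on $n$ and $L$, the set $\{v=0\}$ is a graph $x_n=\psi(x',t)$ with $\|\psi\|_{C^j}\le C(n,L,j)$ for all $j$.
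\end{lem}
\pf Since $v$ and $\nabla v$ are uniformly H\"older continuous, $y=(x',v)$ are coordinates near $0$. The function $x_n=w(y,t)$ is bounded in every $W^{2,1}_q$ and solves a uniformly parabolic equation
$$\partial_tw-a^{ij}(\nabla w)\partial_{ij}w=-b\chi_{\{y_n>0\}}\partial_nw$$
with smooth $a^{ij}$. This equation is invariant under translations in $(y',t)$. Difference quotients in these variables therefore solve linear equations with H\"older continuous leading coefficients and with first order coefficients bounded in every $L^q$. By interior $L^q$-estimates \cite[Chapter IV]{LSU} and induction, all $(y',t)$-derivatives of $w$ are locally bounded in $W^{2,1}_q$. Take $\psi=w|_{y_n=0}$.\eop

\begin{lem}[Sublevel sets]\label{sub}
For $|A|=1$ and $\epsilon>0$ we have $\gamma(\{|q_A|\le\epsilon\})\le C\epsilon^{1/2}$ and
$$\int_{\{|q_A|\le\epsilon(1+|x|)^3\}}(1+|x|^2)\,d\gamma\le C\epsilon^\beta$$
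with $\beta=1/4$. If two eigenvalues of $A$ have modulus at least $\delta>0$, then every $\beta\in(0,1)$ is admissible, with $C=C(n,\beta,\delta)$.
\end{lem}
\pf Let $A$ be diagonal and $\epsilon<1/2$. Fixing all variables except one with $|a_i|\ge n^{-1/2}$ gives the first bound. If $|a_i|,|a_j|\ge\delta$, the law of $a_ix_i^2+a_jx_j^2$ has density at most $C(1+\log^+(1/|y|))$, and the first bound improves to $C\epsilon\log(1/\epsilon)$. The integral bounds follow by splitting at $|x|=\epsilon^{-\eta}$ with small $\eta>0$.\eop

The functional which governs the singularities is
$$F(A)=\int q_A^+\,d\gamma,\qquad\hbox{with gradient}\qquad G(A)=\int_{\{q_A>0\}}(x\otimes x-{\rm Id})\,d\gamma .$$
For $A\ne0$ the function $q_A$ has mean zero and vanishes only on a null set. Hence $F$ is $C^1$ away from $0$, and $F(A)=G(A):A\ge c|A|$. The map $G$ is odd, homogeneous of degree $0$, and equivariant under orthogonal conjugation. If $A$ is diagonal, then by symmetry so is $G(A)$. We denote by $G_i$ the entry corresponding to $a_i$.

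\begin{lem}[Formulas for the gradient]\label{form}
Let $A\ne0$ be diagonal, let $\rho$ be the density of the law of $q_A$ under $\gamma$, and put $g(a)=\int_0^\infty\rho(-a\tau)e^{-\tau/2}d\tau$ for $a\ne0$.\\
1) $G_i=a_ig(a_i)$ if $a_i\ne0$, and $|G_i|\le C(|a_i|/|A|)^{1/2}$ for all $i$. If $\tr A\ne0$, then $\rho$ is continuous at $0$, and $\tr G=g(0)\tr A$ with $g(0):=2\rho(0)$.\\
2) $\rho$ is unimodal. If $\rho$ is non-increasing on $(0,\infty)$, then $g$ is strictly increasing on $(-\infty,0)$ and $g(0-)=2\rho(0+)$.\\
3) Let $\sigma_A$ be the measure $\gamma(x)|Ax|^{-1}d{\cal H}^{n-1}$ on $\{q_A=0,\ Ax\ne0\}$, and put $\lambda_0=\int d\sigma_A$ and $\lambda_i=\int x_i^2\,d\sigma_A$. These are lower semicontinuous functions of $A$ with values in $[0,\infty]$, homogeneous of degree $-1$. With the convention $\infty\cdot0=0$,
$$G_i=\lambda_ia_i,\qquad\tr G=\lambda_0\tr A .$$
\end{lem}
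\pf 1) Let $X$ have law $\gamma$, let $Y=q_A(X)$, and let $Z$ be an independent $\chi^2_2$-variable, whose density is $\frac12e^{-\tau/2}$. Multiplying the $\chi^2_1$-density by its argument gives the $\chi_3^2$-density. Therefore
\begin{equation}\label{bias}
\mathbb E[X_i^2\varphi(Y)]=\mathbb E[\varphi(Y+a_iZ)]
\end{equation}
for bounded $\varphi$. In particular $G_i=\mathbb P(Y+a_iZ>0)-\mathbb P(Y>0)$. This equals $a_ig(a_i)$ if $a_i\neq 0$. Its modulus is at most $\mathbb P(|Y|\le|a_i|Z)$, to which Lemma \ref{sub} applies.

For $a_i\ne0$ the density $\rho_i$ of $Y+a_iZ$ is continuous, and $\rho_i(0)=g(a_i)/2$. Multiplying (\ref{bias}) by $a_i$ and summing yields $(y+\tr A)\rho(y)=\sum a_i\rho_i(y)$, which proves the last assertion.

2) $Y$ is infinitely divisible with $\kappa(y)=\frac12\sum_{a_iy>0}e^{-y/(2a_i)}$, so Theorem \ref{yam} applies. Since $Y$ has mean zero, $\rho$ does not vanish identically on $(0,\infty)$. If it is non-increasing there, it tends to $0$ at infinity, and the claims on $g$ follow from the definition.

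3) If $a_i=0$ then $G_i=0$. If $a_i\ne0$, integrate $(x_i^2-1)\gamma=-\partial_i(x_i\gamma)$ over $\{q_A>0\}$ along lines parallel to $e_i$. As the unit normal of $\{q_A=0\}$ is $Ax/|Ax|$, the area formula gives $G_i=\lambda_ia_i$. Summing and using $\sum a_ix_i^2=\tr A$ on $\{q_A=0\}$ gives the trace. Lower semicontinuity holds because, locally in $\{Ax\ne0\}$, the surface $\{q_A=0\}$ depends smoothly on $A$.\eop

\section{Main Results}
All statements are local. After translating and rescaling we may assume that $u$ solves (\ref{gen}) in $Q_2$ and that there
\begin{equation}\label{norm}
|u-p_{A_0}|\le L,\qquad f\ge1/L,\qquad\|f\|_{C^\alpha}+\|h\|_{C^\alpha}\le L
\end{equation}
for some $\alpha\in(0,1)$ and some symmetric $A_0$. Except in Proposition \ref{examples} we take $A_0=0$. The constants in Proposition \ref{red} and Lemma \ref{escape} depend only on $n,L,\alpha$.

Fix $\zeta\in C_0^\infty(Q_{3/2})$, radial in $x$, with $\zeta=1$ on $Q_1$, and put $\tilde u=p_{A_0}+\zeta(u-p_{A_0})$. By interior gradient estimates, $S=(\partial_t-\Delta)\tilde u$ is bounded by $C$ on $\R^{n+1}$. From now on $r=e^{-s}$, and a dot denotes $d/ds$. For $z=(x,t)$ we define
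$$A(z,s)=r^{-2}\int\tilde u\big(x+ry,\,t-\tfrac{r^2}2\big)\,(y\otimes y-{\rm Id})\,d\gamma(y).$$
This is the Hessian at $z$ of the caloric extension of $\tilde u(\cdot,t-r^2/2)$. It is continuous in $(z,s)$, and $|A(z,0)-A_0|\le C$. By Duhamel's formula,
\begin{equation}\label{exact}
\dot A=\int S\big(x+ry,\,t-\tfrac{r^2}2\big)\,(y\otimes y-{\rm Id})\,d\gamma(y),\qquad\hbox{so that }|\dot A|\le C .
\end{equation}
Let $s^*(z)=-\log|\nabla u(z)|$, which is $+\infty$ on $\Sigma$.

\begin{pro}[Reduction to a gradient flow]\label{red}
Let $z\in\overline{Q_{1/2}}$, $u(z)=0$ and $A=A(z,s)$.\\
1) For $r\le1/2$, the function $u_{z,r}-r^{-1}\nabla u(z)\cdot x-p_A$ and its gradient are bounded by $C$ on $\overline{Q_1}$.\\
2) For a.e. $s\in(0,s^*(z))$ with $A\ne0$,
\begin{equation}\label{ode}
\dot A=f(z)G(A)+E,\qquad|E|\le C(e^{-\alpha s}+|A|^{-\beta}),
\end{equation}
where $\beta=1/4$. If two eigenvalues of $\theta$ have modulus at least $\delta$, every $\beta\in(0,1)$ is admissible, with $C$ depending also on $\beta$ and $\delta$.
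\end{pro}
\pf Let $U=\tilde u_{z,r}$ and let $V$ be the caloric extension of $U(\cdot,-2)$. Then $|U-V|+|\nabla(U-V)|\le C$ on $\R^n\times[-1,1]$. Up to a quadratic polynomial, $V$ is the heat potential of a function bounded by $C$ and supported in $\{t\le-2\}$. Hence for $t\ge-1$
$$|D^3V|+|D^4V|\le C\int_1^\infty(\tau^{-3/2}+\tau^{-2})\,d\tau\le C .$$
Moreover $D^2V(0)=A(z,s-\log2)=A+O(1)$. Taylor's formula and $\partial_tV=\Delta V$ show that $U-r^{-1}\nabla u(z)\cdot x-p_A$ and its gradient are bounded by $C(1+|x|)^3$ on $\R^n\times[-1,1]$. This contains 1).

If $s<s^*(z)$, it follows that $|2U(y,-\frac12)-q_A(y)|\le C(1+|y|)^3$. So the value of $S$ in (\ref{exact}) differs from $f(z)\chi_{\{q_A>0\}}(y)+h(z)$ by at most
$$Cr^\alpha(1+|y|)+C\chi_{\{|q_A|\le C(1+|y|)^3\}} .$$
Here the first term also covers the region $|ry|\ge1/2$. The constant $h(z)$ contributes nothing to the integral, and Lemma \ref{sub} gives 2).\eop

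For small $\tau$ the ordered eigenvalues of $A+\tau G(A)$ are $a_i+\tau G_i$, because $a_i=a_j$ implies $G_i=G_j$. Ordered eigenvalues are $1$-Lipschitz functions of the matrix. Thus (\ref{ode}) implies
\begin{equation}\label{eig}
|\dot a_i-f(z)G_i|\le|E|\quad\hbox{for a.e. }s .
\end{equation}
Let $\Gt(\theta)=G(\theta)-F(\theta)\theta$ be the gradient of $F$ on the unit sphere, and let $\varepsilon(s)=e^{-\alpha s}+|A|^{-1/4}$, so that $|E|\le C\varepsilon$.

\begin{lem}[Escape to infinity]\label{escape}
There is $M_0$ with the following property. If $z$ is as in Proposition \ref{red}, $0\le s_0<s^*(z)$ and $M=|A(z,s_0)|\ge M_0$, then $|A|\ge M/2+c(s-s_0)$ on $[s_0,s^*)$, and
$$\int_{s_0}^{s^*}\frac{\varepsilon}{|A|^{7/8}}\,ds\le CM^{-1/8},\qquad\int_{s_0}^{s^*}\frac{|\Gt(\theta)|^2}{|A|}\,ds\le C .$$
\end{lem}
\pf With $f=f(z)$, equation (\ref{ode}) gives
\begin{equation}\label{polar}
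\frac d{ds}|A|=fF(\theta)+O(|E|),\qquad|A|\dot\theta=f\Gt(\theta)+O(|E|).
\end{equation}
As long as $|A|\ge M_0/2$ we have $\frac d{ds}|A|\ge c-Ce^{-\alpha s}$. For large $M_0$ this proves the lower bound on $|A|$, and the first integral bound follows. For the second, integrate $\frac d{ds}F(\theta)=(f|\Gt|^2+O(|E|))/|A|$ and use that $F(\theta)$ is bounded.\eop

The next proposition is the algebraic core of the paper.

\begin{pro}[Critical directions]\label{crit}
A matrix $A\ne0$ is parallel to $G(A)$ if and only if it is a positive multiple of a profile. Each profile $\bar A$ satisfies $G(\bar A)=\bar A$. Moreover $\lambda_i(\bar A)=1$ if $\bar a_i\ne0$, and $\lambda_i(\bar A)=\lambda_0(\bar A)$ if $\bar a_i=0$, where
$$\lambda_0=1\hbox{ for cylinders},\qquad\lambda_0=\frac{k+l}{k+l-2}\in(1,\infty]\hbox{ for cones}.$$
\end{pro}
\pf Let $A$ be diagonal and parallel to $G(A)$. Since $G(A):A>0$, we may scale so that $G(A)=A$. Replacing $A$ by $-A$ if necessary, we may assume that $\rho$ has a mode $y_0\le0$. By Lemma \ref{form}, every non-zero eigenvalue solves $g(a)=1$, and $g$ is strictly increasing on $(-\infty,0)$.

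If $\tr A\ne0$, then $2\rho(0)=g(0)=1$, so $A$ has no negative eigenvalue. If $\tr A=0$, then $A$ has a negative eigenvalue, all negative eigenvalues coincide, and $2\rho(0+)>1$.

In both cases $\psi(y)=2\rho(-y)-1$ is non-negative on $(0,-y_0)$ and non-increasing on $(-y_0,\infty)$, with limit $-1$. Hence there is $y_1\ge0$ such that $(y_1-y)\psi(y)\ge0$ for a.e. $y>0$. It follows that
$$2a\,e^{y_1/(2a)}\,(g(a)-1)=\int_0^\infty\psi(y)\,e^{(y_1-y)/(2a)}\,dy$$
is strictly decreasing in $a>0$. So all positive eigenvalues coincide, and $A$ is a multiple of a cylinder if $\tr A\ne0$ and of a cone if $\tr A=0$.

Conversely, for such matrices Lemma \ref{form} shows that $G(A)$ is parallel to $A$. For $p_k$, with $Y$ a $\chi_k^2$-variable,
$$kG_1=\mathbb E(Y-k)^+=2c_k .$$
For $p_{k,l}$, let $R=X_1^2+\dots+X_{k+l}^2$ and $B=(X_1^2+\dots+X_k^2)/R$. Then $B$ has the Beta$(\frac k2,\frac l2)$ law and is independent of $R$, so that
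$$kG_1=\mathbb E\big((k+l)B-k\big)^+=2c_{k,l}.$$
In these two integrals the integrands are multiples of the derivatives of $y^{k/2}e^{-y/2}$ and $b^{k/2}(1-b)^{l/2}$. This proves $G(\bar A)=\bar A$.

Lemma \ref{form} 3) now gives $\lambda_i=1$ for $\bar a_i\ne0$, and $\lambda_0=1$ for cylinders. If $\bar a_i=0$, then $\sigma_{\bar A}$ has a standard Gaussian factor in $x_i$, so $\lambda_i=\lambda_0$. For a cone, the radius $\varrho$ in $\R^{k+l}$ is distributed under $\sigma_{\bar A}$ like $c\varrho^{k+l-3}e^{-\varrho^2/2}d\varrho$. Since $\int\varrho^2d\sigma_{\bar A}=k+l$, this gives the value of $\lambda_0$.\eop

\begin{theo}[Classification and uniqueness of blow-up limits]\label{main}
Let $u$ solve (\ref{gen}) and let $z^0$ be supercharacteristic. Then there is a profile $\bar A$ such that $A(z^0,s)/s\to f(z^0)\bar A$ as $s\to\infty$, and
$$\frac{u_{z^0,r}}{|\log r|}\longrightarrow f(z^0)\,p_{\bar A}\quad\hbox{as }r\to0,$$
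locally uniformly in $\R^{n+1}$ together with the gradients. If $u$ is stationary, $\bar A$ is a cone.
\end{theo}
\pf By Proposition \ref{red} 1), $A=A(z^0,\cdot)$ is unbounded, so Lemma \ref{escape} applies with $s^*=\infty$. The new time $\tau=\int ds/|A|$ tends to infinity, because $|A|\le C(1+s)$. As a function of $\tau$, the direction $\theta$ is Lipschitz and $|\Gt(\theta)|^2$ is integrable. Therefore $\Gt(\theta)\to0$. By Proposition \ref{crit}, the zeros of $\Gt$ form finitely many conjugacy classes. Since $\theta$ is continuous, it approaches a single class. In other words, its eigenvalues converge.

Near this class, let $P_+(\theta)$ and $P_-(\theta)$ be the spectral projections belonging to the eigenvalues close to the positive and to the negative limit. One of them may be $0$. They are smooth functions of the matrix. Since $\theta$ and $\Gt(\theta)$ are diagonal in the same basis, the derivative of $P_\pm$ in the direction $\Gt(\theta)$ is zero. Thus (\ref{polar}) gives
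\begin{equation}\label{proj}
\Big|\frac d{ds}P_\pm(\theta)\Big|\le C\frac{|E|}{|A|},
\end{equation}
which is integrable. Hence $\theta$ converges to $\bar\theta=\bar A/|\bar A|$ for a profile $\bar A$. Then $\dot A\to f(z^0)G(\bar\theta)=f(z^0)\bar A$. Proposition \ref{red} 1) gives the convergence on $Q_1$, and scaling gives it on every $Q_R$. For stationary $u$ the limit does not depend on $t$.\eop

To compare different points we need to know that almost non-negative matrices stay almost non-negative.

\begin{lem}[Pinching]\label{pinch}
There are $\delta_0>0$ and $M_1\ge M_0$ such that, in the situation of Lemma \ref{escape}, if $M\ge M_1$ and $a_n\ge-\delta_0\tr A$ at $s_0$, then $\tr A\ge|A|/2$ on $[s_0,s^*)$. The same holds for $-A$ in place of $A$.
\end{lem}
\pf Let first $A\ge0$, $A\ne0$. Then $\rho$ cannot be non-decreasing on $(-\infty,0)$. Otherwise Lemma \ref{form} 2), applied to $-A$, would make $g$ strictly decreasing on $[0,\infty)$, contradicting $\sum a_ig(a_i)=g(0)\tr A$.

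Convexity of the distribution function on $(-\infty,0)$ is a closed condition on $A$. Hence, for small $\delta_0$, every $A$ in ${\cal C}=\{A\ne0:a_n\ge-2\delta_0\tr A\}$ has a negative mode and satisfies $\tr A\ge|A|/2$. If $A\in\cal C$ and $a_n<0$, it follows that
$$G_n=a_ng(a_n)\ge a_ng(0)=a_n\frac{\tr G}{\tr A},$$
and then (\ref{eig}) gives $\frac d{ds}(a_n/\tr A)\ge-C|E|/|A|$. For large $M_1$ the integral of $C|E|/|A|$ is less than $\delta_0$, so $A$ never leaves $\cal C$. The last statement holds because $G$ is odd.\eop

\begin{theo}[Structure of the singular set]\label{manifold}
In the situation of Theorem \ref{main} there are $\delta>0$ and a $C^1$-manifold ${\cal M}\subset\R^n$, with tangent space $\ker\bar A$ at $x^0$, such that the following holds.\\
1) All points of $\Sigma\cap Q_\delta(z^0)$ are supercharacteristic, and those with $t=t^0$ satisfy $x\in\cal M$.\\
2) If $\bar A$ is a cylinder, then $x\in\cal M$ for all $(x,t)\in\Sigma\cap Q_\delta(z^0)$, and any two such points satisfy
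$$|t-t'|\le C\frac{|x-x'|^2}{\big|\log|x-x'|\big|} .$$
\end{theo}
\pf Let $z^0=0$, fix a large $s_0$, and put $M=|A(0,s_0)|$. Choose $\delta$ so small that $|A(z,s_0)-A(0,s_0)|\le1$ on $\overline{Q_\delta}$. Lemma \ref{escape} then applies at all points of $\Sigma\cap\overline{Q_\delta}$, so they are supercharacteristic. Let $K=\Sigma\cap\overline{Q_\delta}$ if $\bar A$ is a cylinder, and $K=\Sigma\cap\overline{Q_\delta}\cap\{t=0\}$ otherwise.

{\sl Step 1.} For distinct $z,z'\in K$ let $r=\max(|x-x'|,|t-t'|^{1/2})$. Evaluating Proposition \ref{red} 1) at the point corresponding to $z'$ gives
\begin{equation}\label{two}
|A(z,s)(x'-x)|\le Cr,\qquad|t'-t|\,|\tr A(z,s)|\le Cr^2 .
\end{equation}
For a cylinder, Lemma \ref{pinch} gives $|\tr A(z,s)|\ge c(s-s_0)$. After decreasing $\delta$ we therefore have $r=|x-x'|$ in both cases, as well as the inequality in 2). In particular $K$ is homeomorphic to its spatial projection $K'$.

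{\sl Step 2.} At a profile, $\lambda_i\ge1=F(\bar A)/|\bar A|^2$ for all $i$. By lower semicontinuity there is a continuous function $\omega$ from the unit sphere to $[0,1]$, equal to $1$ near the zeros of $\Gt$, such that
$$\lambda_i(A)\ge\underline\lambda(A):=\frac78\,\omega(\theta)\frac{F(\theta)}{|A|}\qquad\hbox{for all $i$ and all }A\ne0 .$$
Since $1-\omega\le C|\Gt|^2$, Lemma \ref{escape} and (\ref{polar}) show that for $z\in K$
\begin{equation}\label{gain}
\int_{s_0}^sf(z)\underline\lambda(A)\ge\frac78\log\frac{|A(z,s)|}M-C,
\end{equation}
with $C$ independent of $s_0$. Define
$$H(A)=\big(AG(A)+\underline\lambda(A){\rm Id}\big)({\rm Id}+A^2)^{-1}.$$
This symmetric matrix is continuous in $A\ne0$, and its eigenvalues are at least $\underline\lambda$. The eigenvalues of $G-AH$ are $(\lambda_i-\underline\lambda)a_i/(1+a_i^2)$. Their modulus is at most $|G_i|/(1+a_i^2)$, so $|G-AH|\le C|A|^{-1/2}$ by Lemma \ref{form} 1).

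{\sl Step 3.} For $z\in K$ let the matrix $N(z,s)$ solve
$$\dot N=-f(z)H(A)N,\qquad N(z,s_0)={\rm Id}/M .$$
By (\ref{gain}), $|N|\le CM^{-1/8}|A|^{-7/8}$. Consequently
$$\Big|\frac d{ds}(AN)\Big|=\big|\big(E+f(z)(G-AH)\big)N\big|\le CM^{-1/8}\frac{\varepsilon}{|A|^{7/8}} .$$
So $N\to0$ and $AN\to\Xi(z)$ uniformly on $K$ as $s\to\infty$, where $\Xi$ is continuous and $|\Xi(0)-\theta(0,s_0)|\le CM^{-1/4}$. For a unit vector $e$, (\ref{two}) gives
$$|\Xi(z)e\cdot(x'-x)|\le|\Xi-AN|\,r+|Ne\cdot A(x'-x)|=o(|x'-x|)$$
uniformly on $K$. By Theorem \ref{whitney}, $\Xi(0)e$ is the gradient at $0$ of a $C^1$-function vanishing on $K'$.

The germ of $K'$ at $0$ does not depend on $s_0$. The gradients at $0$ of $C^1$-functions vanishing on this germ form a linear space. Letting $s_0\to\infty$, we see that it contains the range of $\bar A$. Choose such functions whose gradients form a basis of this range, and let $\cal M$ be their common zero set near $0$.\eop

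In particular, a point of type $p_{k,l}$ with $k+l=n$ is an isolated singular point of a stationary solution.

\begin{theo}[Rate of convergence to a cone]\label{rate}
Suppose that in Theorem \ref{main} the profile is a cone of type $p_{k,l}$, and let $m=\max(k,l)$. Then for small $r$
$$\sup_{Q_1}\big|u_{z^0,r}-|\log r|\,f(z^0)\,p_{\bar A}\big|\le C|\log r|^{\frac m{m+2}} .$$
Moreover $\tr A(z^0,s)=O(s^\eta)$ for every $\eta>0$.
\end{theo}
\pf Dividing $u$ by $f(z^0)$, we may assume $f(z^0)=1$. A cone has two non-zero eigenvalues, so $|E|\le Cs^{-\beta}$ for every $\beta<1$.

Let $b$ be either $\tr A$ or an eigenvalue $a_i$ with $\bar a_i=0$. Then $\dot b=\lambda b+O(|E|)$, where $\lambda$ is $\lambda_0(A)$ or $\lambda_i(A)$. By Proposition \ref{crit} and lower semicontinuity, $\lambda\ge1/s$ for large $s$. Hence $\frac d{ds}(|b|/s)\ge-Cs^{-1-\beta}$. Since $b/s\to0$, integration over $(s,\infty)$ gives $|b|\le Cs^{1-\beta}$. This proves the last assertion. From now on let $\beta=3/4$.

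It remains to control the spreads $b_+=a_1-a_k$ and $b_-=a_{n-l+1}-a_n$. For $a_i>0$, Lemma \ref{form} 1) reads $G_i=\phi(A,a_i)$, where
$$\phi(A,a)=\int_{\{q_A<0\}}e^{q_A/(2a)}d\gamma,\qquad\partial_a\phi(A,a)=\frac1{2a^2}\int q_A^-\,e^{-q_A^-/(2a)}d\gamma .$$
The function $\partial_a\phi$ is locally Lipschitz and homogeneous of degree $-1$ in $(A,a)$, $a>0$. We claim that
$$\partial_a\phi(\bar A,\bar a_1)=\nu_+:=\frac k{k+2}.$$
Write $q_{\bar A}=\bar a_1(Y-W)$, where $Y$ and $lW/k$ are independent with laws $\chi^2_k$ and $\chi^2_l$. Since $\phi(\bar A,\bar a_1)=\bar a_1$, the number in question is the mean of $(W-Y)/2$ for the probability density proportional to
$$Y^{k/2-1}\,W^{l/2-1}\,e^{-(k+l)W/(2k)}\quad\hbox{on }\{0<Y<W\}.$$
Given $W$, this mean is $W/(k+2)$, and the mean of $W$ is $k$. This proves the claim.

Put $\nu_-=l/(l+2)$. By (\ref{eig}) and the mean value theorem, applied to $A$ and to $-A$,
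\begin{equation}\label{spread}
\dot b_\pm=\Lambda_\pm b_\pm+O(|E|),
\end{equation}
where $\Lambda_+=\partial_a\phi(A,a)$ for some $a\in[a_k,a_1]$, and likewise for $\Lambda_-$. Thus $s\Lambda_\pm=\nu_\pm+O(|A/s-\bar A|)$.

Suppose that $b_++b_-=O(s^\kappa)$ for some $\kappa\in[\frac14,1)$. The trace and the small eigenvalues are $O(s^{1/4})$, and by (\ref{proj}) the projections $P_\pm$ converge at the rate $s^{-3/4}$. Hence $|\theta-\bar\theta|=O(s^{\kappa-1})$. Then (\ref{polar}) and $F(\bar\theta)=|\bar A|$ give $|A-s\bar A|=O(s^\kappa)$.

Since $s\Lambda_\pm\to\nu_\pm<1$, Gronwall's inequality shows that the supposition holds for some $\kappa<1$. But then $\Lambda_\pm-\nu_\pm/s$ is integrable. As $\nu_\pm>1/4$, (\ref{spread}) now shows that $s^{-\nu_\pm}b_\pm$ has a finite limit. So we may take $\kappa=m/(m+2)$, and Proposition \ref{red} 1) finishes the proof.\eop

We turn to combustion fronts, where no growth assumption is needed.

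\begin{theo}[Singularities of advancing fronts]\label{adv}
Let $u$ be an advancing solution of (\ref{par}). Then every point of $\Sigma$ is supercharacteristic, and its blow-up limit is, after a rotation, one of $p_1,\dots,p_n$.
\end{theo}
\pf Let the point be $0$. Put $A=A(0,s)$, $M(r)=1+|A|$ and $\mu(r)=\operatorname{ess\,inf}_{Q_r}\partial_tu$. For small $r$, Proposition \ref{red} 1) gives
\begin{equation}\label{mu}
0<c\le\mu(r)\le u_r(0,1)\le\tr A+C .
\end{equation}
We claim that for some $\varrho\in(0,1/2)$
\begin{equation}\label{claim}
\mu(\varrho r)\ge\Big(1+\frac\varrho{M(r)}\Big)\mu(r)\qquad\hbox{for all }r<\varrho .
\end{equation}
Otherwise there are $r_j<1/j$ such that $\mu(r_j/j)-\mu_j<\mu_j/(jM_j)$, where $\mu_j=\mu(r_j)$ and $M_j=M(r_j)$. Let $\chi_j=\chi_{\{u_{r_j}>0\}}$. The function $v_j=\partial_tu_{r_j}-\mu_j$ is non-negative in $Q_1$, and $(\partial_t-\Delta)v_j=\partial_t\chi_j$ is a non-negative measure. Hence $v_j$ dominates a.e. the Green potential of this measure in $Q_1$.

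Let $K$ be a compact subset of $Q^-=B_1\times(-1,0)$. For large $j$, the Green function with pole in $K$ is bounded from below on $Q_{1/j}$ by a positive constant. Therefore
$$(\partial_t\chi_j)(K)\le C_K\operatorname*{ess\,inf}_{Q_{1/j}}v_j\le\frac{C_K\,\mu_j}{jM_j}.$$
In $Q_1$ we have $|\nabla u_{r_j}|\le CM_j\le C(M_j/\mu_j)\,\partial_tu_{r_j}$. Approximating the Heaviside function by smooth increasing functions, we obtain $|\nabla\chi_j|\le C(M_j/\mu_j)\,\partial_t\chi_j$ as measures. Since also $\mu_j\le CM_j$ by (\ref{mu}), the total variation of $\chi_j$ on $K$ tends to $0$. So a subsequence of $\chi_j$ converges in $L^1_{\rm loc}(Q^-)$ to a constant.

If the origin is supercharacteristic, this contradicts Theorem \ref{main}, because all cones and cylinders change sign in $Q^-$. If it is not, a subsequence of $u_{r_j}$ converges uniformly on $\overline{Q_1}$ to a function $U$ with $U(0)=0$ and $U(0,t)\le ct$ for $t<0$. The constant must then be $0$, so $U$ is caloric and non-positive in $Q^-$. This contradicts the strong maximum principle, and (\ref{claim}) is proved.

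Since $M(\varrho^i)\le Ci$, iteration of (\ref{claim}) yields $\mu(\varrho^i)\ge c\,i^\kappa$ for some $\kappa>0$. By (\ref{mu}), $\tr A\ge cs^\kappa$ for large $s$. Thus the origin is supercharacteristic, and its profile is not $-p_k$. By the last assertion of Theorem \ref{rate}, it is not a cone either.\eop

The set $\{u=0\}$ of an advancing solution is the graph $t=T(x)$ of a continuous function on an open subset of $\Omega$. We call $T$ the {\em ignition time}.

\begin{cor}[Regularity of the ignition time]\label{time}
Let $u$ be an advancing solution of (\ref{par}).\\
1) $T$ is locally of class $C^{1,1}$ and twice differentiable at every point. Its critical points correspond to the points of $\Sigma$, and elsewhere it is $C^\infty$.\\
2) At each critical point $D^2T=-P/k$, where $P$ is an orthogonal projection of rank $k\ge1$. The nearby critical points lie in a $C^1$-manifold of dimension $n-k$.\\
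3) For $n\ge2$, the set of times at which singular points occur has ${\cal H}^{(n-1)/2}$-measure zero. In particular, for $n\le3$ the front is smooth at almost every time.
\end{cor}
\pf Near a point of $\{u=0\}\setminus\Sigma$, Lemma \ref{reg} applies. There $\partial_t\psi\ne0$, because $\partial_tu\ge c$ and $\nabla u$ is bounded. So $T$ is smooth and $\nabla T\ne0$. At $z^0\in\Sigma$, Theorem \ref{adv} and the monotonicity of $u$ in $t$ give
\begin{equation}\label{Tlim}
r^{-2}\big(T(x^0+rx)-t^0\big)\longrightarrow-\frac{|Px|^2}{2k}\quad\hbox{locally uniformly}.
\end{equation}
In particular $\nabla T(x^0)=0$.

Now let $z=(x,T(x))\notin\Sigma$ tend to $z^0$, so that $s^*=s^*(z)\to\infty$. Lemmas \ref{escape} and \ref{pinch} apply at $z$ with a fixed large $s_0$. They show that $M^*=|A(z,s^*)|\to\infty$ and that $\theta^*=A(z,s^*)/M^*$ has trace at least $1/2$. Choose $r=|\nabla u(z)|/M^*$. Then $s=s^*+\log M^*$, and hence $A(z,s)=A(z,s^*)+O(\log M^*)$. Proposition \ref{red} 1) gives
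$$\frac{u_{z,r}(y,\tau)}{M^*}=e\cdot y+p_{\theta^*}(y,\tau)+o(1)\quad\hbox{on }Q_1,\qquad e=\frac{\nabla u(z)}{|\nabla u(z)|}.$$
By Lemma \ref{reg} and compactness, the zero set of the left-hand side is, near $0$, close in $C^2$ to the graph $\tau=-(e\cdot y+\frac12y\cdot\theta^*y)/\tr\theta^*$. Therefore $|\nabla T(x)|\le3r$ and $|D^2T(x)|\le3$ for $z$ close to $z^0$.

It follows that $\nabla T$ is continuous and that, near $x^0$, it has a bounded derivative outside its zero set. Hence it is locally Lipschitz. The convergence (\ref{Tlim}) then holds in $C^1_{\rm loc}$, which means that $\nabla T$ is differentiable at $x^0$ with derivative $-P/k$. Together with Theorem \ref{manifold} this proves 1) and 2).

By Theorem \ref{manifold} 2), the critical set is locally covered by $Cr^{1-n}$ balls of radius $r$, and the critical values in each ball lie in an interval of length $Cr^2/|\log r|$. This proves 3). For $n=1$ the critical points are isolated.\eop

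Last, we show that the list cannot be shortened. The fixed point construction is that of \cite{AW}.

\begin{pro}[Existence of all singularities]\label{examples}
Each cone is the blow-up limit of a solution of (\ref{ell}). If $m=\max(k,l)\ge2$, the solution can be chosen such that the left-hand side in Theorem \ref{rate} is at least $c|\log r|^{m/(m+2)}$ for small $r$. Each cylinder is the blow-up limit of a solution of (\ref{par}), which for $+p_k$ can be chosen advancing.
\end{pro}
\pf Since we can add dummy variables, we may assume that $\ker\bar A=0$. Adding them also shows that the dimension in Theorem \ref{manifold} is optimal.

Let $\bar A$ be a diagonal cone. If $m\ge2$, let $B$ be diagonal with entries $1$ and $-1$ in a block of size $m$ and zeros elsewhere. If $m=1$, let $B=0$. Put $A_0=M(\bar A+\epsilon B)$ and $\beta_j(y)=\min(jy^+,1)$. To an even function $w\in C(\overline{B_2})$ assign the Newtonian potential of $\chi_{B_2}\beta_j(p_{A_0}+w)$, minus its value at $0$. This map is continuous, and its range is bounded in every $W^{2,q}(B_2)$, independently of $M$ and $j$. By Schauder's theorem it has a fixed point $w_j$. Let $w$ be a limit of the $w_j$ and $u=p_{A_0}+w$. Since $D^2u=0$ a.e. on $\{u=0\}$, the function $u$ solves (\ref{ell}). It is even and $u(0)=0$, so $0\in\Sigma$. Moreover (\ref{norm}) holds with $L$ independent of $M$.

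For large $M$, Lemma \ref{escape} applies with $s_0=0$, and $\tr A=O(1)$ by Proposition \ref{red} 1). As long as $\theta$ stays in a small neighborhood of the conjugacy class of $\bar\theta$, (\ref{ode}) holds with $\beta=3/4$ and (\ref{spread}) holds with $|A|\Lambda_\pm$ close to $\nu_\pm F(\theta)$. For each block of size at least $2$ we thus have $\frac25F(\theta)\le|A|\Lambda_\pm\le F(\theta)$. By (\ref{polar}),
$$\frac d{ds}\frac{b_\pm}{|A|}\le C\frac{|E|}{|A|},\qquad\frac d{ds}\frac{b_\pm}{|A|^{2/5}}\ge-C\frac{|E|}{|A|^{2/5}} .$$
The first inequality gives $b_\pm/|A|\le C\epsilon+CM^{-1/8}$. So, for small $\epsilon$ and large $M$, the direction $\theta$ never leaves the neighborhood, and the blow-up limit is of type $p_{k,l}$.

Let $m\ge2$ and let $b$ be the spread of the block containing $B$. Initially $b|A|^{-2/5}\ge c\epsilon M^{3/5}$, while $\int_0^\infty|E||A|^{-2/5}ds\le C$. For large $M$ it follows that $b\ge cs^{2/5}$. If the limit of $s^{-m/(m+2)}b$ were $0$, integrating (\ref{spread}) from infinity would give $b=O(s^{1/4})$. So the limit is positive, and Proposition \ref{red} 1) gives the lower bound.

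For cylinders take $A_0=\pm M\,{\rm Id}$, and repeat the construction with the heat potential in $Q_2$ and functions $w$ that are radial in $x$. Then $A(0,s)$ is a multiple of the identity. By Lemma \ref{escape} it is unbounded and never vanishes, so the limit is $\pm p_k$. For the sign $+$ we may work in the class of $w$ that are non-decreasing in $t$, which the map preserves. Then $\partial_tu\ge kM$.\eop

\section{Open Questions}
Uniqueness of the blow-up limit remains to be settled at singular points of (\ref{ell}) with at most quadratic growth, where our reduction does not apply. For advancing fronts we do not know whether almost every time is regular when $n\ge4$, nor whether the singular times are locally finite when $n=2$.

\end{document}
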